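\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,hypertexnames=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\rK}{\mathrm K}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sH}{\mathscr H}
\newcommand{\sM}{\mathscr M}
\newcommand{\sO}{\mathscr O}
\newcommand{\sP}{\mathscr P}
\newcommand{\sW}{\mathscr W}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
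\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\del}{\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}

\title{Singular monopoles and slices in the affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every compact connected Lie group, we prove that framed monopoles on $\R^3$ with Dirac singularities and maximal symmetry breaking are classified by generalised slices in the affine Grassmannian. The $L^2$ metric makes these slices hyperk\"ahler, and it is complete if the singularities have minuscule charges.
\end{abstract}

{\small\noindent\textbf{MSC2020:} 53C07; 14D21, 53C26}

\section{Introduction}

Let $G$ be a compact connected Lie group. A monopole on an open subset of $\R^3$ consists of a connection $A$ on a principal $G$--bundle and a section $\Phi$ of the adjoint bundle such that
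\begin{equation}\label{Eq_Bogomolny}
  F_A=*d_A\Phi .
\end{equation}
Fix a maximal torus $T$ and a regular element $m\in i\ft$, the mass. Call a root $\alpha$ positive if $\alpha(m)>0$, and denote by $2\rho$ the sum of the positive roots. Set $\phi:=i\Phi$, and write $[\phi]$ for the point of the closed positive chamber conjugate to $\phi$.

Fix a finite set $P=\{p_1,\dots,p_N\}\subset\R^3$, dominant cocharacters $\lambda_1,\dots,\lambda_N$, and an arbitrary cocharacter $\mu$. We study monopoles on $\R^3\setminus P$ which have a Dirac singularity of charge $\lambda_j$ at $p_j$ (Definition~\ref{Def_Dirac}) and charge $\mu$ at infinity:
\[
  [\phi]=m+\frac{\mu}{2r}+o(r^{-1})\quad\text{as } r:=|x|\to\infty .
\]
For large $r$ the frames in which $\phi=[\phi]$ form a $T$--bundle, on which $A$ induces a connection $A^0$. Write $x=(t,z)\in\R\times\C$ and $p_j=(t_j,z_j)$. After a rotation, the $z_j$ are distinct. A framing is an $A^0$--parallel section of the $T$--bundle along the far end of the negative $t$--axis. Denote by $\sM_\mu$ the set of isomorphism classes of framed monopoles.

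If $P=\emptyset$, then $\sM_\mu$ is a space of based rational maps to the flag manifold. This is due to Donaldson \cite{Don84} for $\mathrm{SU}(2)$, Hurtubise \cite{Hur} for the classical groups, and Jarvis \cite{Jar} in general. For singular monopoles, Bullimore, Dimofte and Gaiotto \cite{BDG} proposed on physical grounds a classification by scattering matrices. Braverman, Finkelberg and Nakajima \cite{BFN} studied the resulting varieties, which are defined as follows.

Denote by $G^c$ the complexification of $G$, and by $U,V\subset G^c$ the unipotent subgroups of the positive and negative roots. Thus $\fg^c=\fu\oplus\fh\oplus\fv$ with $\fh=\ft\otimes\C$. The \emph{generalised slice} $\sW_\mu$ is the variety of regular maps $S\colon\C\setminus\{z_1,\dots,z_N\}\to G^c$ such that
\begin{align}
  S&=g_1(z-z_j)^{\lambda_j}g_2 &&\text{near } z_j,\label{Eq_Cartan}\\
  S&=u\,e^{\xi}z^\mu\,v &&\text{near }\infty.\label{Eq_Gauss}
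\end{align}
Here $g_1,g_2$ are $G^c$--valued and holomorphic at $z_j$. The maps $u,\xi,v$ take values in $U,\fh,V$, are holomorphic at $\infty$, and equal $1,0,1$ there.

For $G$ adjoint of type ADE and $N=1$, the variety $\sW_\mu$ is the open stratum of the Coulomb branch of a quiver gauge theory. For $N>1$ one obtains the open strata of its deformations \cite{BFN}. Physics predicts that these varieties are moduli spaces of singular monopoles \cite{CK,BDG}, and that they are hyperk\"ahler. The algebraic definition of the Coulomb branch provides neither monopoles nor a metric. This article proves both predictions.

\begin{theorem}\label{Thm_Main}
For all $G$, $m$, $P$, $\lambda_j$ and $\mu$ as above, the scattering matrix of the operator $\nabla_t-i\Phi$ defines a bijection
\[
  \sM_\mu\to\sW_\mu .
\]
\end{theorem}

\begin{theorem}\label{Thm_HK}
The tangent space of $\sW_\mu$ at any point is naturally isomorphic to the space of $L^2$ solutions, in Coulomb gauge, of the linearisation of \eqref{Eq_Bogomolny} at the corresponding monopole. The resulting $L^2$ metric on $\sW_\mu$ is hyperk\"ahler. One of its complex structures is the given one, and the associated complex symplectic form is a constant multiple of the one defined by the rational $r$--matrix. If every $\lambda_j$ is minuscule, then the metric is complete.
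\end{theorem}

\begin{remark}
Singular monopoles of rank two on $\R^3$ were studied by Kronheimer \cite{Kro} and by Cherkis and Kapustin \cite{CK}. Kapustin and Witten \cite{KW} related Dirac singularities to Hecke modifications. Correspondences like Theorem~\ref{Thm_Main} are known on the product of a compact Riemann surface with an interval \cite{Nor} or a circle \cite{CH}, and on $S^1\times\C$ \cite{Moc}.

Hyperk\"ahler metrics on the slices were known for $P=\emptyset$, in type A through bow varieties \cite{NT}, and for dominant $\mu$ through circle-invariant instantons on $\R^4$, which corresponds to $m=0$; cf.~\cite{BF}. To my knowledge, neither theorem was known for general $G$ and $\mu$.
\end{remark}

\begin{remark}
The method comes from the work of Jacob, S\'a Earp and Walpuski \cite{JSW} on tangent cones of Hermitian Yang--Mills (HYM) connections. They fix the holomorphic structure and write the unknown metric as $H_\diamond e^s$, with $H_\diamond$ built from the expected cone. They bound $s$ by a scalar differential inequality, and obtain decay of $\nabla s$ by testing against Green's function. Here the cones are Dirac monopoles, one at each $p_j$ and one at infinity.

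Solving Dirichlet problems under a barrier is an idea found, for instance, in \cite{Ban}. Proposition~\ref{Prop_Removal} is essentially due to Mochizuki and Yoshino \cite{MY}; see also \cite{HW}. The proof of Proposition~\ref{Prop_Decay} follows Jaffe and Taubes \cite{JT}. The main new ingredients are the model metric attached to the decomposition \eqref{Eq_Gauss} and the proof that every monopole, and every $L^2$ deformation, is asymptotic to such a model.
\end{remark}

We do not treat non-regular masses. We also do not study the metric near the lower strata of a singular Coulomb branch. Here are two examples.

\begin{example}
Let $G=\mathrm U(2)$, $\lambda_j=(1,0)$ and $\mu=(N-1,1)$. Then $\sW_\mu$ consists of the polynomial matrices
\[
  S=\begin{pmatrix} q(z)&a\\ b&z-c\end{pmatrix}
  \quad\text{with } a,b,c\in\C\text{ and }\det S=\prod_j(z-z_j).
\]
This is the surface $ab=-\prod_j(c-z_j)$, which underlies the multi-Taub--NUT space, in agreement with \cite{CK}.
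\end{example}

\begin{example}
Let $G$ be adjoint of type $D_n$, $E_6$ or $E_7$. Take $N=1$, $\lambda_1$ a minuscule fundamental coweight, and $\mu=\lambda_1-\sum_i n_i\alpha_i^\vee$ with arbitrary integers $n_i\geq0$. By \cite{BFN}, $\sW_\mu$ is the entire Coulomb branch of a quiver gauge theory with gauge group $\prod_i\mathrm U(n_i)$ and one flavour. Theorem~\ref{Thm_HK} equips it with a complete hyperk\"ahler metric of real dimension $4\sum_i n_i$.
\end{example}

\section{Reduction to a problem about metrics}

Fix an embedding $G\subset\mathrm U(n)$. Set $\sD=(\sD_1,\sD_2):=(\nabla_t-\phi,\,2\nabla_{\bar z})$. Two of the three components of \eqref{Eq_Bogomolny} say that $[\sD_1,\sD_2]=0$. The complexified bundle $\sP$ then has local frames annihilated by $\sD$. Their transition functions are holomorphic in $z$ and locally constant in $t$. As in \cite{Moc}, we call such bundles and frames \emph{mini-holomorphic}.

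A \emph{metric} on $\sP$ is a reduction to $G$. In a mini-holomorphic frame $e$ it is a function $H_e$ with values in $\exp(i\fg)$, and $H_{eg}=g^*H_eg$. A metric determines $(A,\Phi)$, with $\phi=\frac12H^{-1}\del_tH$. The third component of \eqref{Eq_Bogomolny} becomes
\[
  \rK_H:=-\del_t(H^{-1}\del_tH)-4\del_{\bar z}(H^{-1}\del_zH)=0 .
\]
This is the HYM equation for $S^1$--invariant metrics on $(\R\times S^1)\times\C$. Accordingly, we write $\nabla:=(\nabla_A,\ad_\Phi)$ and $\Delta_H:=\nabla^*\nabla$. The scalar Laplacian is $\Delta=-\sum\del_i^2$.

We recall the standard facts about two metrics $H_0$ and $H_1=H_0e^s$; see \cite{Sim} and \cite[Appendix A]{JW}. Their pointwise distance is $|s|$, and
\begin{equation}\label{Eq_Convexity}
  \Delta|s|^2+2|\upsilon(s)\sD s|^2=2\tr\bigl((\rK_{H_1}-\rK_{H_0})s\bigr)
  \quad\text{with }\upsilon(s):=\sqrt{\frac{e^{\ad_s}-1}{\ad_s}} .
\end{equation}
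Since $\upsilon(s)$ is the identity on $\ker\ad_s$, it follows that, weakly,
\begin{equation}\label{Eq_Subharmonic}
  \Delta|s|\leq|\rK_{H_0}|_{H_0}+|\rK_{H_1}|_{H_1}.
\end{equation}

We also need the \emph{interior estimates} of \cite[Proposition 1]{BS} and \cite[Theorem C.1]{JW}. Suppose that on a unit ball the Higgs field and curvature of $H_0$ are bounded with all derivatives, $\rK_{H_1}=0$, and $|s|$ is bounded. Then all derivatives of $s$ are bounded on smaller balls. The equation for $s$ can then be read as a linear equation with bounded coefficients. In particular, on smaller balls,
\begin{equation}\label{Eq_Interior}
  |\nabla s|\lesssim\sup|s|+\sup|\rK_{H_0}| .
\end{equation}

For a cocharacter $\mu$, denote by $\sP_\mu$ the bundle over $\R^3\setminus\{0\}$ with mini-holomorphic frames $f_\pm$ over $\{r\pm t>0\}$ and $f_+=f_-z^\mu$. The \emph{Dirac monopole} $H_{m,\mu}$ is the metric given in these frames by $e^{h_\pm}$ with
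\begin{equation}\label{Eq_h}
  h_\pm:=2mt\pm\mu\log(r\pm t).
\end{equation}
These functions are harmonic, and $\phi=m+\mu/2r$. In a frame in which the metric is $e^h$ with $h\in i\ft$, a root vector $E_\alpha$ has norm
\begin{equation}\label{Eq_RootNorm}
  e^{\alpha(h)/2}|E_\alpha| .
\end{equation}
Thus $\fu$--valued functions of polynomial growth are exponentially small on $\{t\leq-r/2\}$. The same holds for $\fv$--valued functions on $\{t\geq r/2\}$.

Define the Hopf map $\pi\colon\C^2\to\R\times\C$ by $\pi(y):=(|y_1|^2-|y_2|^2,2y_1y_2)$, so that $r=|y|^2$. Pulling back by $\pi$ identifies mini-holomorphic bundles over a punctured ball with $S^1$--equivariant holomorphic bundles over a punctured ball. A direct computation gives
\[
  -\sum_i\del_{\bar y_i}(H^{-1}\del_{y_i}H)=r\,\rK_H .
\]
Hence monopoles pull back to HYM metrics. The pullback of $(\sP_\lambda,H_{0,\lambda})$ is flat, with unitary holomorphic frame $f_+(\sqrt2y_1)^{-\lambda}=f_-(\sqrt2y_2)^\lambda$.

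\begin{definition}[Kronheimer \cite{Kro}]\label{Def_Dirac}
A monopole $(\sP,H)$ on a punctured ball has a \emph{Dirac singularity of charge $\lambda$} if $\pi^*(\sP,H)$ extends smoothly over $0$, and the action of $S^1$ on the fibre over $0$ is conjugate to that for $\sP_\lambda$.
\end{definition}

In this situation, an equivariant holomorphic trivialisation near $0\in\C^2$ identifies $\sP$ with $\sP_\lambda$, and $H$ is at bounded distance from $H_{0,\lambda}$. By Hartogs' theorem, mini-holomorphic automorphisms of $\sP_\lambda$ and mini-holomorphic sections of $\ad\sP_\lambda$ are bounded near the puncture. Therefore, being at bounded distance from $H_{0,\lambda}$ does not depend on the identification.

Let $X_-$ be the complement of the closed upward vertical rays starting at the $p_j$, and $X_+$ the complement of the downward ones. These two sets cover $\R^3\setminus P$. For $S\in\sW_\mu$, denote by $\sP_S$ the bundle with mini-holomorphic frames $e_\pm$ over $X_\pm$ and
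\[
  e_+=e_-S .
\]
Condition \eqref{Eq_Cartan} says exactly that $\sP_S\cong\sP_{\lambda_j}$ near $p_j$.

\begin{definition}\label{Def_Adapted}
A metric $H$ on $\sP_S$ is \emph{adapted} if it is at bounded distance from $H_{0,\lambda_j}$ near each $p_j$, and
\[
  H_{e_-}\sim e^{h_-}\text{ on }\{t\leq-r/2\},\quad
  H_{e_-u}\sim e^{h_-}\text{ on }\{|t|\leq r/2\},\quad
  H_{e_+}\sim e^{h_+}\text{ on }\{t\geq r/2\}.
\]
Here $\sim$ means that the distance tends to zero as $r\to\infty$.
\end{definition}

If $H$ is adapted and $R$ is large, then \eqref{Eq_Gauss} and \eqref{Eq_RootNorm} show that
\begin{equation}\label{Eq_Diagonal}
  H_{e_-u}\text{ is at bounded distance from }e^{h_-}\text{ on all of }\{|z|\geq R\}.
\end{equation}

\begin{theorem}\label{Thm_Existence}
For each $S\in\sW_\mu$, the bundle $\sP_S$ has exactly one adapted metric $H_S$ with $\rK_{H_S}=0$. This monopole has a Dirac singularity of charge $\lambda_j$ at $p_j$, and $[\phi]\to m$ at infinity.
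\end{theorem}

\begin{theorem}\label{Thm_Frames}
Let $(\sP,H)$ be a monopole on $\R^3\setminus P$ with Dirac singularities of charges $\lambda_j$ and with $[\phi]\to m$ at infinity.
\begin{enumerate}
\item It has charge $\mu$ at infinity for some cocharacter $\mu$. There are $S\in\sW_\mu$ and an isomorphism $\sP\cong\sP_S$ under which $H$ is adapted.
\item Along the negative $t$--axis, $e_-e^{-h_-/2}$ is asymptotic to a framing.
\item If $H$ is also adapted under an isomorphism $\sP\cong\sP_{S'}$ with $S'\in\sW_{\mu'}$, then $\mu'=\mu$ and $e'_\pm=e_\pm\tau$ for a constant $\tau\in T$.
\end{enumerate}
\end{theorem}

These results imply Theorem~\ref{Thm_Main}. Indeed, replacing $e_\pm$ by $e_\pm\tau$ and $S$ by $\tau^{-1}S\tau$ preserves adaptedness, and the framings form a $T$--torsor. Hence a framing selects exactly one pair $e_\pm$. The corresponding $S$ is, by definition, the scattering matrix of the framed monopole. The inverse map is $S\mapsto(\sP_S,H_S)$ with the framing from part 2. This monopole has charge $\mu$ by part 3.

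Theorem~\ref{Thm_Existence} is proved in the next two sections, and Theorem~\ref{Thm_Frames} in Section~\ref{Sec_Frames}.

\paragraph{Conventions and notation.}
The symbol $\lesssim$ hides a constant which may depend on the fixed data and on the monopole or scattering matrix at hand, but not on the point of $\R^3$. The constant $\delta>0$ may decrease, and the radius $R$ may increase, from line to line. A quantity is \emph{negligible} if it and each of its derivatives is $O(e^{-\delta r})$.

\section{A priori \texorpdfstring{$C^0$}{C0} estimate}

\begin{prop}\label{Prop_Model}
The bundle $\sP_S$ has an adapted metric $H_\diamond$ such that $\rK_{H_\diamond}$ vanishes near $P$ and $|\rK_{H_\diamond}|\lesssim(1+r)^{-3}$. Near infinity its Higgs field and curvature are bounded with all derivatives, and $[\phi]\to m$.
\end{prop}

\begin{proof}
Choose smooth functions $\chi_1,\chi_2,\chi_3$ of $t/r$ which pass from $0$ to $1$ inside the intervals $(-\frac34,-\frac12)$, $(-\frac14,\frac14)$ and $(\frac12,\frac34)$ respectively. Write $u^\chi:=\exp(\chi\log u)$. For $r\geq R$ and $|t|\leq3r/4$, set
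\begin{equation}\label{Eq_Gamma}
  \gamma:=u^{\chi_1}e^{\chi_2\xi}z^\mu v^{\chi_3}z^{-\mu}.
\end{equation}
Define a smooth isomorphism $\Psi_S\colon\sP_\mu\to\sP_S$ over $\{r\geq R\}$ by
\[
  f_-\mapsto e_-\ \text{ if } t\leq-\tfrac34r,\qquad
  f_-\mapsto e_-\gamma\ \text{ if } |t|\leq\tfrac34r,\qquad
  f_+\mapsto e_+\ \text{ if } t\geq\tfrac34r .
\]
These prescriptions match by \eqref{Eq_Gauss}.

We have $\Psi_S^*\sD=\sD+b_S$ with $b_S=\gamma^{-1}\sD\gamma$, which is supported where one of the $\chi_i$ varies. Where $\chi_1$ varies, $b_S$ is $\fu$--valued. Where $\chi_3$ varies, it is $\fv$--valued. In both regions it is negligible by \eqref{Eq_RootNorm}. Where $\chi_2$ varies, $b_S=\xi\,\sD\chi_2$ is $\fh$--valued and $\xi=O(r^{-1})$. Therefore, with respect to $H_{m,\mu}$,
\begin{equation}\label{Eq_b}
  |\nabla^kb_S|\lesssim r^{-2-k}\quad\text{for each }k\geq0 .
\end{equation}

Let $H_\diamond$ equal $(\Psi_S)_*H_{m,\mu}$ near infinity and $H_{0,\lambda_j}$ near $p_j$. It extends over the remaining compact set because $G^c/G$ is contractible. It is adapted by \eqref{Eq_RootNorm}. Near infinity $|\rK_{H_\diamond}|\lesssim|\nabla b_S|+|b_S|^2$, so the remaining assertions follow from \eqref{Eq_b}.
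\end{proof}

\begin{prop}\label{Prop_C0}
There is a unique adapted metric $H_S=H_\diamond e^s$ with $\rK_{H_S}=0$. For large $r$ it satisfies $|s|+|\nabla s|\lesssim r^{-3/4}$. In particular, $[\phi]\to m$.
\end{prop}

\begin{proof}
On a compact K\"ahler manifold with non-empty boundary, the Dirichlet problem for HYM metrics has a unique solution, which is the limit of the heat flow \cite[Theorem 1]{Don92}. The flow preserves $S^1$--invariance and compatibility with the $G^c$--structure. Apply this to $S^1\times\Omega_i$, where $\Omega_i:=\bar B_i(0)\setminus\bigcup_jB_{1/i}(p_j)$ and $i$ is large. We obtain solutions $H_\diamond e^{s_i}$ on $\Omega_i$ with $s_i=0$ on $\del\Omega_i$. By \eqref{Eq_Subharmonic} and the maximum principle,
\[
  |s_i|(x)\leq\int_{\R^3}\frac{|\rK_{H_\diamond}|(x')}{4\pi|x-x'|}\,dx'
  \lesssim\frac{\log(2+r)}{1+r}\lesssim(1+r)^{-3/4}.
\]
By the interior estimates, a subsequence converges smoothly on compact subsets of $\R^3\setminus P$. The limit is an adapted solution, and \eqref{Eq_Interior} bounds $\nabla s$.

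The distance between two adapted solutions is bounded, subharmonic on $\R^3\setminus P$, and tends to zero at infinity. Points are removable for bounded subharmonic functions, so the distance vanishes.
\end{proof}

\section{A priori Morrey estimate}

The following result completes the proof of Theorem~\ref{Thm_Existence}. The argument is the Green's function estimate of \cite[Section 4]{JSW}, applied to the pullback under the Hopf map.

\begin{prop}\label{Prop_Removal}
Let $H=H_{0,\lambda}e^s$ be a metric on $\sP_\lambda$ over a punctured ball. If $\rK_H=0$ and $s$ is bounded, then $H$ has a Dirac singularity of charge $\lambda$.
\end{prop}

\begin{proof}
After pulling back and rescaling, $H=e^s$ is a HYM metric on the trivial bundle over $B_2\setminus\{0\}\subset\C^2$. Since $s$ is bounded, the four-dimensional form of \eqref{Eq_Convexity} gives $|\nabla s|^2\lesssim-\Delta|s|^2$.

Let $\chi$ be a standard cut-off function equal to one on $B_1\setminus B_\varepsilon$ and supported in $B_2\setminus B_{\varepsilon/2}$. Since $|y|^{-2}$ is harmonic, $\Delta(\chi|y|^{-2})$ is supported in two dyadic annuli, where it is $O(|y|^{-4})$. Therefore, uniformly in $\varepsilon$,
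\[
  \int_{B_1\setminus B_\varepsilon}|y|^{-2}|\nabla s|^2
  \lesssim\int\bigl|\Delta(\chi|y|^{-2})\bigr|\,|s|^2\lesssim1 .
\]

Rescale a dyadic annulus to unit size. By the interior estimates, the matrix $H$ satisfies $|\nabla H|\lesssim1$ there. The HYM equation then gives $|\Delta H|\lesssim|\nabla H|$. Thus the $L^2$ norm of $\nabla^2H$, and hence of $F_H$, is bounded by that of $\nabla s$ on a slightly larger annulus. Scaling back and summing over the annuli yields
\[
  \int_{B_{1/2}}|F_H|^2\lesssim\int_{B_1}|y|^{-2}|\nabla s|^2<\infty .
\]
A HYM metric with $L^2$ curvature on a punctured ball in $\C^2$ extends smoothly to the locally free extension of the bundle \cite[Theorem 2]{BS}. Here that extension is the trivial bundle, with the $S^1$--action of $\pi^*\sP_\lambda$.
\end{proof}

\section{Proof of Theorem \ref{Thm_Frames}}\label{Sec_Frames}

Where $\phi$ is regular, a section of the adjoint bundle splits into a diagonal part, which commutes with $\phi$, and an off-diagonal part, marked by $\perp$. Likewise $A=A^0+a$ with $a$ off-diagonal.

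\begin{prop}\label{Prop_Decay}
Let $(A,\Phi)$ be a monopole on $\R^3\setminus P$. Suppose that $\|[\phi]-m\|_{L^2(B_3(x))}\leq\varepsilon(|x|)$ for a function $\varepsilon$ tending to zero at infinity. Then on $\{r\geq R\}$ the form $a$ is negligible, and
\[
  [\phi]=m+\frac\mu{2r}+O(r^{-2})
\]
for some $\mu\in i\ft$. The radius $R$ and the constants depend only on $G$, $m$, $P$ and $\varepsilon$.
\end{prop}

\begin{proof}
Set $\psi:=\nabla_A\Phi$. By the Bianchi identity $\nabla_A^*\nabla_A\Phi=0$, so
\[
  2|\psi|^2=-\Delta(|\Phi|^2-|m|^2).
\]
Integrating against a cut-off function shows that $\|F_A\|_{L^2(B_2(x))}\to0$ as $x\to\infty$. By Uhlenbeck's $\varepsilon$--regularity theorem \cite{Uhl} for the associated instanton, $\psi$ and all its derivatives tend to zero. In particular, $[\phi]\to m$ uniformly, and $\ad_\Phi$ is uniformly invertible on off-diagonal sections for large $r$.

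Set $q:=[\Phi,\psi]$. Then
\[
  |\psi^\perp|\lesssim|q|\quad\text{and}\quad
  |(\nabla_A\psi)^\perp|\lesssim|\nabla_Aq|+|\psi||q| .
\]
By the Weitzenb\"ock formula, $\Delta_H\psi$ is a sum of brackets of components of $\psi$. Moreover,
\[
  \Delta_Hq_i=[\Phi,\Delta_H\psi_i]-2\sum_k[\psi_k,\nabla_k\psi_i].
\]
Since diagonal elements commute, $|\Delta_Hq|\leq o(1)(|q|+|\nabla_Aq|)$. As $q$ is off-diagonal, we obtain $\Delta|q|^2+\delta|q|^2\leq0$ for $r\geq R$. By the maximum principle $q$ decays exponentially, and by interpolation so do its derivatives. Since $\psi^\perp=[a,\Phi]$, the form $a$ is negligible.

The diagonal part of $\nabla_A^*\nabla_A\Phi=0$ now says that $\Delta[\phi]$ is negligible. After cutting off, $[\phi]-m$ is therefore the Newtonian potential of an exponentially decaying function. This gives the expansion.
\end{proof}

We now prove Theorem~\ref{Thm_Frames}. Define $h_\pm$ by \eqref{Eq_h} with $\mu$ from Proposition~\ref{Prop_Decay}. Set $B:=T^cU$ and
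\[
  Y_\pm:=\{\pm t\geq R\}\cup\{|z|\geq R\}.
\]
Each construction on $Y_-$ below has a mirror image on $Y_+$, with $V$ in place of $U$.

\setcounter{step}{0}
\begin{step}
Over $Y_-$, the bundle $\sP$ has a mini-holomorphic reduction to $B$ which differs negligibly from the reduction defined by $\phi$.
\end{step}

In a $T$--frame, reductions close to the one defined by $\phi$ have the form $\exp(\sigma)B$ with $\sigma\in\fv$ small. Such a reduction is $\sD_1$--parallel if and only if
\[
  \nabla^0_t\sigma=[\phi,\sigma]+Q(\sigma)a_t ,
\]
where $Q$ is a smooth function given by the action of $\fg^c$ on $G^c/B$. On $\fv$ we have $\ad_\phi\leq-2\delta$. Downward rays starting in $Y_-$ stay in $Y_-$. Hence, in $A^0$--parallel frames along these rays, the contraction mapping principle solves
\[
  \sigma(t)=\int_{-\infty}^t\exp\Bigl(\int_{t'}^t\ad_\phi\Bigr)\bigl(Q(\sigma)a_t\bigr)(t')\,dt' .
\]
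Differentiating the equation shows that $\sigma$ is negligible.

Since $[\sD_1,\sD_2]=0$, the $\sD_2$--derivative of this section of $\sP/B$ solves the linearised equation along each ray. It is bounded as $t\to-\infty$, whereas non-zero solutions of the linearised equation grow exponentially in that direction. Thus it vanishes.

\begin{step}
The quotient of this $B$--bundle by $U$ has a mini-holomorphic frame $\ell_-$ in which the induced metric is $e^{k_-}$, with $k_--h_-=O(r^{-1})$ for $t\leq r/2$.
\end{step}

Vertical lines meet $Y_-$ in intervals. The $B$--bundle is therefore pulled back from a holomorphic bundle over $\C$, and is trivial. Choose any mini-holomorphic frame $\ell_-$ of the quotient.

The $B$--bundle meets the $G$--bundle in a $T$--bundle. With respect to this $T$--bundle, the off-diagonal part of $(A,\Phi)$ is negligible by Step 1. The diagonal part is the abelian pair determined by $k_-$. Consequently, $\del_tk_--2[\phi]$ and $\Delta k_-$ are negligible.

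It follows that $\del_t(k_--h_-)=O(r^{-2})$. Thus $k_--h_-$ converges as $t\to-\infty$, locally uniformly in $z$, and the limit is harmonic on $\C$. Multiplying $\ell_-$ by the exponential of an entire function makes the limit zero. Integrating from $t=-\infty$ then gives the estimate.

\begin{step}
Construction of $e_\pm$ and $S$.
\end{step}

Lift $\ell_-$ to a mini-holomorphic frame $e_-$ of the $B$--bundle. This is possible because holomorphic $U$--bundles over $\C$ are trivial. Extend $e_-$ to $X_-$ by $\sD_1$--parallel transport. Construct $e_+$ in the same way, and define $S$ by $e_+=e_-S$. Since $\sP\cong\sP_{\lambda_j}$ near $p_j$, condition \eqref{Eq_Cartan} holds.

On $\{|z|\geq R\}$ the two Borel reductions are opposite. They intersect in a mini-holomorphic $T^c$--bundle, which differs negligibly from the complexified $T$--bundle. The frames $\ell_\pm$ lift uniquely to frames $\tilde\ell_\pm$ of this intersection. Write
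\[
  \tilde\ell_-=e_-u,\qquad\tilde\ell_+=\tilde\ell_-d,\qquad e_+=\tilde\ell_+v .
\]
Then $S=udv$, where $u,d,v$ are holomorphic in $z$ and take values in $U,T^c,V$.

Evaluating Step 2 at $t=0$ gives $d^*d=|z|^{2\mu}(1+O(|z|^{-1}))$. Hence $\mu$ is a cocharacter, and $dz^{-\mu}$ extends over $\infty$ with value in $T$. Changing $\ell_+$ by a constant in $T$ makes this value $1$.

Splitting Laurent series, inductively along the central series of $U$, gives a unique factorisation $u=u_0u_1$ with $u_0$ entire, $u_1$ holomorphic at $\infty$, and $u_1(\infty)=1$. Replace $e_-$ by $e_-u_0$, and treat $v$ likewise. Now \eqref{Eq_Gauss} holds. The map $S$ is meromorphic on $\mathbf P^1$, hence rational, and $S\in\sW_\mu$.

\begin{step}
The metric $H$ is adapted, and part 2 holds.
\end{step}

The condition near $P$ was noted after Definition~\ref{Def_Dirac}. By Step 2, $H_{e_-u}\sim e^{h_-}$ on $\{|z|\geq R,\ t\leq r/2\}$. By \eqref{Eq_RootNorm}, also $H_{e_-}\sim e^{h_-}$ on $\{|z|\geq2R,\ t\leq-r/2\}$.

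It remains to consider $|z|\leq2R$ and $t\to-\infty$. Along each vertical ray use a parallel frame of the $T$--bundle from Step 2. For a suitable such frame, $e_-$ is represented by $n\,e^{k_-/2}$, where $n$ is $U$--valued and
\[
  \del_tn=\tfrac12[\del_tk_-,n]+O(e^{-\delta r})\,n .
\]
We have $\frac12\del_tk_-\to m$, and the matrix $n-1$ lies in the sum of the positive eigenspaces of $\ad_m$. Therefore $n\to1$ as $t\to-\infty$, uniformly for $|z|\leq2R$. This proves adaptedness. It also proves part 2, because the two $T$--bundles and their connections differ negligibly.

\begin{step}
Part 3 holds.
\end{step}

Write $e'_\pm=e_\pm g_\pm$ with $g_\pm$ entire. For fixed $z$, adaptedness implies that $e^{h_-/2}g_-e^{-h'_-/2}$ approaches $G$ as $t\to-\infty$. In particular, $e^{mt}g_-e^{-mt}$ grows at most polynomially, so $g_-\in B$.

Write $g_-=n_-\tau_-$ with $n_-\in U$ and $\tau_-\in T^c$. Then $\tau_-e^{(h_--h_-')/2}$ approaches $T$. Hence $\mu'=\mu$, and the holomorphic map $\tau_-$ takes values in $T$ and is constant. Similarly, $g_+=n_+\tau_+$ with $n_+\in V$ and $\tau_+\in T$ constant.

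Now compare the decompositions \eqref{Eq_Gauss} of $S$ and of $S'=g_-^{-1}Sg_+$. This gives $\tau_-=\tau_+$, and $n_\pm\to1$ as $z\to\infty$. By Liouville's theorem, $n_\pm=1$.
\qed

\section{Infinitesimal deformations}

The smoothness of generalised slices is known; see \cite{MW}. We include a proof because we need the description of the tangent space.

Identify a variation $\dot S$ with the section $\eta$ of $\ad\sP_S$ whose matrix in the frame $e_-$ is $\dot SS^{-1}$. For $|z|\geq R$, superscripts $\fu,\fh,\fv$ denote the components of a section with respect to the frame $e_-u$.

\begin{prop}\label{Prop_Smooth}
The variety $\sW_\mu$ is smooth of dimension $\langle2\rho,\sum_j\lambda_j-\mu\rangle$. Its tangent space at $S$ consists of those $\eta$ which are holomorphic on $\C\setminus\{z_1,\dots,z_N\}$ and satisfy the following conditions.
\begin{enumerate}
\item Near $z_j$, the section $\eta$ is the difference of a section which is holomorphic at $z_j$ in the frame $e_-$ and one which is holomorphic at $z_j$ in the frame $e_+$.
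\item Near $\infty$, the matrices of $\eta^\fu$ and $\eta^\fh$ in the frame $e_-$, and that of $\eta^\fv$ in the frame $e_+$, are $O(z^{-1})$.
\end{enumerate}
\end{prop}

\begin{proof}
These conditions are the linearisations of \eqref{Eq_Cartan} and \eqref{Eq_Gauss}. They define a locally free sheaf $\sF$ on $\mathbf P^1$ with stalks
\[
  \sO\fg^c+\Ad_S\sO\fg^c\ \text{ at }z_j
  \quad\text{and}\quad
  z^{-1}\sO\cdot\Ad_u(\fu\oplus\fh\oplus\Ad_{z^\mu}\fv)\ \text{ at }\infty .
\]
Its Euler characteristic is the asserted dimension.

Along a small extension of Artin rings, a deformation of $S$ lifts over $\C\setminus\{z_1,\dots,z_N\}$, and so do the factors in \eqref{Eq_Cartan} and \eqref{Eq_Gauss}. The obstruction to matching these lifts lies in $H^1(\sF)$. It suffices to show that this group vanishes.

By Serre duality, $H^1(\sF)^*$ consists of the $\fg^c$--valued polynomials $n$ such that $\Ad_{S^{-1}}n$ is polynomial and $\tr(n\eta)=O(z^{-2})$ for all $\eta\in\sF_\infty$. The last condition implies that $n$ modulo $\fu$ and $\Ad_{S^{-1}}n$ modulo $\fv$ are $O(z^{-1})$. Both therefore vanish. Hence $\Ad_{u^{-1}}n\in\fu\cap\fv=0$.
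\end{proof}

Fix $S$ and set $H:=H_S$. We identify a variation of $(A,\Phi)$ with the induced variation $\beta=(\beta_1,\beta_2)$ of $\sD$. The operators
\[
  I_1\beta:=i\beta,\qquad I_2\beta:=(-\beta_2^*,\beta_1^*),\qquad I_3:=I_1I_2
\]
and the forms $\omega_k:=\langle I_k\cdot,\cdot\rangle_{L^2}$ make up the usual flat hyperk\"ahler structure, for which \eqref{Eq_Bogomolny} is the moment map equation \cite{AH}.

Let $\sG\subset L^2$ be the closure of the set of all $\sD\zeta$ with $\zeta$ skew-Hermitian and compactly supported in $\R^3\setminus P$. By \eqref{Eq_Bogomolny}, the spaces $\sG,I_1\sG,I_2\sG,I_3\sG$ are mutually orthogonal, and $\sD^*\sD=\Delta_H$. Orthogonality to $\sG$ is the Coulomb gauge condition. Orthogonality to the other three spaces is the linearisation of \eqref{Eq_Bogomolny}. Set $\sE:=\sG\oplus I_1\sG$ and
\[
  \sH_S:=(\sE\oplus I_2\sE)^\perp
  =\{\beta\in L^2:\sD_1\beta_2=\sD_2\beta_1,\ \sD^*\beta=0\}.
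\]
This is a quaternionic vector space. Cutting off near $P$ and near infinity shows that
\begin{equation}\label{Eq_Exact}
  |\zeta|\lesssim(1+r)^{-3/4}\ \text{ and }\ \sD\zeta\in L^2
  \quad\Longrightarrow\quad\sD\zeta\in\sE .
\end{equation}

For $k=0,1,2$, fix a positive continuous function $w_k$ on $\R^3\setminus P$ which equals $|x-p_j|^{-k/2}$ near $p_j$ and $r^{-3/4-k}$ near infinity. Note that $w_1\in L^2$ and $w_1^2\lesssim w_2$. Let $\sX$ and $\sY$ be the Banach spaces of sections of $\ad\sP_S$ defined by the norms
\[
  \|\zeta\|_\sX:=\|\zeta/w_0\|_{L^\infty}+\|\nabla\zeta/w_1\|_{L^\infty}+\|\Delta_H\zeta/w_2\|_{L^\infty},
  \qquad
  \|f\|_\sY:=\|f/w_2\|_{L^\infty}.
\]

\begin{prop}\label{Prop_Linear}
The operator $\Delta_H\colon\sX\to\sY$ is an isomorphism. Every $\beta\in\sH_S$ is $O(r^{-2})$ at infinity, and near $p_j$ it equals $\sD\zeta_j$ with $\zeta_j$ bounded.
\end{prop}

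\begin{proof}
By Kato's inequality, $\Delta|\zeta|\leq|\Delta_H\zeta|$. The Newtonian potential of $w_2$ is $O(w_0)$. As in Proposition~\ref{Prop_C0}, for $\|f\|_\sY\leq1$ there is thus a unique solution of $\Delta_H\zeta=f$ with $|\zeta|\lesssim w_0$. It remains to bound $\nabla\zeta$.

Near $p_j$, the section $\pi^*\zeta$ is bounded and has bounded Laplacian with respect to a smooth connection. It is therefore $C^1$ across the origin, which gives $|\nabla\zeta|\lesssim w_1$ there.

Near infinity, $\nabla\zeta$ is bounded by estimates on unit balls. By Proposition~\ref{Prop_Decay}, $\Delta_H$ preserves the splitting $\zeta=\zeta^0+\zeta^\perp$ up to negligible coefficients. Hence
\[
  |\Delta\zeta^0|\lesssim w_2\quad\text{and}\quad\Delta|\zeta^\perp|+\delta|\zeta^\perp|\lesssim w_2 .
\]
The scalar gradient estimate on balls of radius $r/2$ gives $|\nabla\zeta^0|\lesssim w_1$. The maximum principle gives $|\zeta^\perp|\lesssim w_2$, and then $|\nabla\zeta^\perp|\lesssim w_2$. This proves the first assertion.

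Let $\beta\in\sH_S$. By the Weitzenb\"ock formula, $\Delta_H\beta$ is a sum of brackets of components of $F_A$ with components of $\beta$ or $\beta^*$. Since $\beta\in L^2$, both $\beta$ and $\nabla\beta$ tend to zero at infinity. Splitting as above, $\beta^\perp$ and $\Delta\beta^0$ decay exponentially. Thus $\beta^0=c/r+O(r^{-2})$, and $c=0$ because $\beta\in L^2$.

Near $p_j$, consider the $(0,1)$--form $\tilde\beta:=\beta_1\bar\del t+\frac12\beta_2\bar\del\bar z$ on $\C^2\setminus\{0\}$. The map $\beta\mapsto\tilde\beta$ is an $L^2$ isometry up to a constant, and it intertwines $\sD$ with $\bar\del$. So $\tilde\beta\in L^2$ is annihilated by $\bar\del$ and $\bar\del^*$ away from $0$. A point has zero capacity, so these equations hold across $0$ and $\tilde\beta$ is smooth. A local $\bar\del$--primitive, averaged over $S^1$, gives $\zeta_j$.
\end{proof}

For $S'$ near $S$, choose smooth isomorphisms $\iota_{S'}\colon\sP_S\to\sP_{S'}$ which depend holomorphically on $S'$, with $\iota_S=\mathrm{id}$, such that
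\[
  \iota_{S'}\text{ is mini-holomorphic near }P
  \quad\text{and}\quad
  \iota_{S'}=\Psi_{S'}\Psi_S^{-1}\text{ near infinity}.
\]
Near $p_j$ this is possible because the orbit map onto a Schubert cell of the affine Grassmannian is a submersion, so the factors in \eqref{Eq_Cartan} can be chosen holomorphically in $S'$. Over the remaining compact set, patch using a partition of unity and the exponential map.

Write $\iota_{S'}^*\sD=\sD+\beta_{S'}$. Then $\beta_{S'}$ vanishes near $P$ and corresponds to $b_{S'}-b_S$ near infinity. By \eqref{Eq_b} and Proposition~\ref{Prop_C0}, uniformly for $S'$ near $S$,
\begin{equation}\label{Eq_Beta}
  |\beta_{S'}|\lesssim w_1\quad\text{and}\quad|\nabla\beta_{S'}|\lesssim w_2 .
\end{equation}
By Cauchy's estimates, $\beta_{S'}$ is holomorphic in $S'$ with respect to the corresponding norms.

Given $\eta\in T_S\sW_\mu$, differentiate $\beta_{S'}$, and the matrices of $\iota_{S'}$ in the frames $e_\pm$, in the direction $\eta$. We obtain a variation $\beta[\eta]$ and sections $\zeta_\pm[\eta]$ over $X_\pm$ with
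\[
  \sD\zeta_\pm[\eta]=\beta[\eta]\quad\text{and}\quad\zeta_-[\eta]-\zeta_+[\eta]=\eta .
\]
By \eqref{Eq_Gamma} and \eqref{Eq_RootNorm}, for large $r$,
\begin{equation}\label{Eq_Zeta}
  \zeta_\pm[\eta]=O(e^{-\delta r})\ \text{ if }\pm t\geq r/2,
  \qquad
  \zeta_-[\eta]=\eta^\fu+\chi_2\eta^\fh\ \text{ if }|t|\leq r/2 .
\end{equation}
Let $\kappa_S(\eta)$ be the orthogonal projection of $\beta[\eta]$ to $\sH_S$. The map $\kappa_S$ is complex linear. By \eqref{Eq_Exact}, it does not depend on the choice of $\iota$. Since $\beta[\eta]$ is locally of the form $\sD\zeta$, it is orthogonal to $I_2\sE$. Hence $\beta[\eta]-\kappa_S(\eta)\in\sE$.

\begin{prop}\label{Prop_KS}
The map $\kappa_S\colon T_S\sW_\mu\to\sH_S$ is an isomorphism.
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}
The map $\kappa_S$ is injective.
\end{step}

Solve $\Delta_H\zeta=\sD^*\beta[\eta]$ with $\zeta\in\sX$. Then $\kappa_S(\eta)=\beta[\eta]-\sD\zeta$. Suppose this vanishes. The sections $n_\pm:=\zeta_\pm[\eta]-\zeta$ are then given by entire functions in the frames $e_\pm$, and their norms tend to zero as $t\to\pm\infty$. By \eqref{Eq_RootNorm}, $n_-$ is $\fu$--valued and $n_+$ is $\fv$--valued.

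Since $\eta=n_--n_+$, we have $n_-=\eta^\fu$ and $n_+=-\eta^\fv$. These are $O(z^{-1})$ by Proposition~\ref{Prop_Smooth}, so they vanish.

\begin{step}
Every $\beta\in\sH_S$ has primitives $\zeta_\pm$ over $X_\pm$ such that $\eta:=\zeta_--\zeta_+$ lies in $T_S\sW_\mu$.
\end{step}

Solve $\sD_2\zeta_-=\beta_2$ on the plane $t=-R$ and integrate in $t$. This gives $\sD\zeta_-=\beta$ on $X_-$. In the frame $e_-$, locally uniformly in $z$ and as $t\to-\infty$, the coefficient of $E_\alpha$ in $\beta$ is $O(t^{-2}e^{-\alpha(h_-)/2})$. The same holds for the coefficients along $\fh$, with $\alpha=0$.

Consequently, the $\fh\oplus\fv$--part of the matrix of $\zeta_-$ converges to an entire function as $t\to-\infty$. Subtract this function. Integrating the coefficient bounds in $t$ now gives
\begin{equation}\label{Eq_Tube}
  |\zeta_-|=O(|t|^{-1})\quad\text{as }t\to-\infty,\text{ locally uniformly in }z.
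\end{equation}
This remains true if we add an entire $\fu$--valued function. Construct $\zeta_+$ in the same way.

On $\{|z|\geq R\}$ use the frame $e_-u$. By \eqref{Eq_Tube} and its mirror image, $\zeta_-^\fv$ and $\zeta_-^\fh$ are obtained by integrating $\beta_1$ from $t=-\infty$, and $\zeta_+^\fu$ and $\zeta_+^\fh$ by integrating from $t=+\infty$. Using \eqref{Eq_Diagonal}, $\del_th_-=2m+O(r^{-1})$ and $|\beta|\lesssim r^{-2}$, we obtain
\begin{equation}\label{Eq_Outer}
  |\zeta_-^\fv|+|\zeta_+^\fu|\lesssim r^{-2},
  \quad\text{and}\quad
  |\zeta_\mp^\fh|\lesssim r^{-1}\ \text{ if }\pm t\leq r/2 .
\end{equation}
In particular, $\eta^\fh=O(z^{-1})$.

Add an entire $\fu$--valued function to $\zeta_-$ to remove the non-negative powers from the Laurent series of $\eta^\fu$ in the frame $e_-$. Treat $\zeta_+$ and $\eta^\fv$ likewise in the frame $e_+$. Now condition 2 of Proposition~\ref{Prop_Smooth} holds. Condition 1 holds because $\eta=(\zeta_--\zeta_j)-(\zeta_+-\zeta_j)$, with $\zeta_j$ from Proposition~\ref{Prop_Linear}.

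\begin{step}
We have $\kappa_S(\eta)=\beta$.
\end{step}

The sections $\zeta_\pm-\zeta_\pm[\eta]$ agree on $X_-\cap X_+$. They define a section $\zeta$ over $\R^3\setminus P$ with $\sD\zeta=\beta-\beta[\eta]$. Near $p_j$ the section $\zeta-\zeta_j$ is mini-holomorphic, so $\zeta$ is bounded there. For $|z|\geq R$,
\[
  \zeta_-=\eta^\fu+\zeta_+^\fu+\zeta_-^\fh+\zeta_-^\fv .
\]
If $|t|\leq r/2$, then $\eta^\fu$ cancels in $\zeta$ by \eqref{Eq_Zeta}. If $t\leq-r/2$, then $\eta^\fu$ is exponentially small. Thus \eqref{Eq_Tube} and \eqref{Eq_Outer} give $|\zeta|\lesssim r^{-1}$ for $t\leq r/2$. By symmetry the same bound holds for $t\geq r/2$. Hence $\sD\zeta\in\sE$ by \eqref{Eq_Exact}.
\end{proof}

\section{Proof of Theorem \ref{Thm_HK}}

Proposition~\ref{Prop_KS} is the first assertion. It equips each tangent space of $\sW_\mu$ with an inner product and a compatible quaternionic structure, in which $I_1$ is the given complex structure.

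\setcounter{step}{0}
\begin{step}
This structure is hyperk\"ahler.
\end{step}

Fix $S$ and $H=H_S$. For $S'$ near $S$ and Hermitian $s\in\sX$, consider $\rK$ for the structure $\sD+\beta_{S'}$ and the metric $He^s$. Conjugate it by $e^{s/2}$ to make it Hermitian with respect to $H$. Since $\rK_H=0$, the result is a sum of terms which are linear in $\Delta_Hs$, linear in $\nabla\beta_{S'}$, or quadratic in $(\nabla s,\beta_{S'})$. Their coefficients are analytic in $s$.

By \eqref{Eq_Beta}, this expression is a smooth function of $(S',s)$ with values in $\sY$. Its derivative in $s$ at $(S,0)$ is $\Delta_H$. By Proposition~\ref{Prop_Linear} and the implicit function theorem, it has a zero $s(S')\in\sX$ depending smoothly on $S'$. The metric $(\iota_{S'})_*(He^{s(S')})$ is adapted, so it equals $H_{S'}$. Define $\vartheta(S')$ by
\[
  \sD+\vartheta(S'):=e^{s(S')/2}(\sD+\beta_{S'})e^{-s(S')/2}.
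\]
Then $\vartheta$ is a smooth map into the space of sections bounded by a multiple of $w_1$, and hence into $L^2$. It realises the monopoles $H_{S'}$ on a fixed $G$--bundle.

At any $S'$, the derivative $d\vartheta(\eta)$ solves the linearised equation. It therefore lies in $\sH_{S'}\oplus\sG$, with $\sG$ taken at $S'$. Its first component is $\kappa_{S'}(\eta)$. This follows from \eqref{Eq_Exact}, because $\iota_{S''}\iota_{S'}^{-1}$ is an admissible choice of isomorphisms centred at $S'$.

Each $\omega_k$ vanishes on $\sG\times(\sH_{S'}\oplus\sG)$. Therefore $\kappa^*\omega_k=\vartheta^*\omega_k$. The right-hand side is the pullback of a constant form, so it is smooth and closed. The three forms determine the metric and the $I_k$ algebraically, so these are smooth too. By Hitchin's lemma \cite[Lemma 6.8]{Hit}, closedness of the three forms implies that the metric is hyperk\"ahler.

\begin{step}
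The complex symplectic form is a constant multiple of
\begin{equation}\label{Eq_Residue}
  \Omega(\eta',\eta):=\sum_j\Res_{z_j}\tr(a_j'\eta)\,dz+\Res_\infty\tr(\eta'^{\,\fu}\eta)\,dz .
\end{equation}
Here $\eta'=a_j'-\Ad_Sb_j'$ in the frame $e_-$, with $a_j'$ and $b_j'$ holomorphic at $z_j$.
\end{step}

By condition 1 of Proposition~\ref{Prop_Smooth}, the residue at $z_j$ does not depend on the choice of $a_j'$.

Regard $\beta$ as the form $\beta_1dt+\frac12\beta_2d\bar z$. Up to a constant, the complex symplectic form on $L^2$ is $\int\tr(\beta\wedge\beta')\wedge dz$. It vanishes on $\sE\times(\sH_S\oplus\sE)$, so we can evaluate it on $\beta=\beta[\eta]$ and $\beta'=\beta[\eta']$.

Let $\Sigma$ be a graph over $\C$ which contains $P$ and agrees with $\{t=0\}$ near infinity. Apply Stokes' theorem, using the primitive $\zeta_-[\eta]$ below $\Sigma$ and $\zeta_+[\eta]$ above. Recall that $\beta'$ vanishes near $P$. By \eqref{Eq_Zeta}, the integrands on large spheres are $O(r^{-3})$. Up to sign, the integral therefore equals
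\[
  \int_\Sigma\tr(\eta\beta')\wedge dz
  =\int_{\Sigma\setminus P}d\bigl(\tr(\eta\,\zeta_-[\eta'])\,dz\bigr).
\]
Near $p_j$, the section $\zeta_-[\eta']$ is a choice of $a_j'$. Near infinity it equals $\eta'^{\,\fu}+\chi_2\eta'^{\,\fh}$, and $\tr(\eta\,\eta'^{\,\fh})=O(z^{-2})$. A second application of Stokes' theorem gives \eqref{Eq_Residue}.

\begin{step}
Up to sign, $\Omega$ is inverse to the $r$--matrix Poisson structure.
\end{step}

We recall the definition of this structure; cf.~\cite{KPW}. Related computations for smooth and for periodic monopoles appear in \cite{FKMM,EP}.

Consider formal products as in \eqref{Eq_Gauss}, but with $u\in U((z^{-1}))$ and $v\in V((z^{-1}))$ arbitrary. The normalised products form the quotient of this space by $U[z]\times V[z]$. Let $F$ be an invariant function. Write
\[
  dF(\eta)=\Res_\infty\tr(L\eta)\,dz\quad\text{with }L\in\fg^c((z^{-1})),
\]
and set $L':=\Ad_{S^{-1}}L$. Split $L=L_++L_-$ into its polynomial part and its $O(z^{-1})$ part, and likewise $L'$. The Hamiltonian vector field of $F$ is
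\[
  \eta_F=(L_++n)-\Ad_S(L'_++n')=n-L_-+\Ad_S(L'_--n'),
\]
where $n\in\fu[z]$ and $n'\in\fv[z]$ restore the normalisation.

By invariance, $L_-$ takes values in $\fu\oplus\fh$, and $L_-'$ in $\fh\oplus\fv$. Hence $\eta_F^\fu=n-L_-+L_-^\fh$. In \eqref{Eq_Residue} we can take $a_j'=L_++n$ for every $j$. The residue theorem then gives
\[
  \Omega(\eta_F,\eta)=\Res_\infty\tr\bigl((L_-^\fh-L)\eta\bigr)\,dz=-dF(\eta),
\]
because $\tr(L_-^\fh\eta)=O(z^{-2})$.

\begin{step}
If every $\lambda_j$ is minuscule, then the metric is complete.
\end{step}

It suffices to show that a smooth path $(S_\tau)_{\tau\in[0,1)}$ of finite length is relatively compact. In a chart from Step 1, the derivative of $\vartheta(S_\tau)$ differs from $\kappa(\dot S_\tau)$ by an element of $\sG$. The Higgs field component of such an element is tangent to the adjoint orbit of $\Phi$ almost everywhere. Therefore
\[
  \|\del_\tau[\phi_\tau]\|_{L^2}\lesssim\|\kappa(\dot S_\tau)\|_{L^2},
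\]
with a universal constant. The functions $[\phi_\tau]-[\phi_0]$ thus form a precompact subset of $L^2(\R^3)$. It follows that Proposition~\ref{Prop_Decay} applies with a single function $\varepsilon$. Hence $R$ and the estimates in Steps 1 and 2 of Section~\ref{Sec_Frames} are uniform in $\tau$.

We claim that $u$, $\xi$ and $v$ are uniformly bounded on $\{|z|\geq2R\}$. For $\xi$, this follows from the bound on $d^*d\,|z|^{-2\mu}$ and from $\xi(\infty)=0$.

For $u$, work on the disc $\{t=-R,\ |z|\leq4R\}$. The curvature, the Borel reduction and $k_-$ are uniformly controlled there. Solving $\bar\del$--equations along the central series of $U$, we lift $\ell_-$ over $\{|z|\leq3R\}$ to a holomorphic frame $e'$ with $H_{e'}^{\pm1}$ uniformly bounded. Then $\tilde\ell_-=e'u'$ with $u'$ uniformly bounded on $\{R\leq|z|\leq3R\}$. Moreover, $u'=u_0u$ with $u_0$ holomorphic in the disc. The Laurent splitting recovers $u$ from $u'$ by finitely many Cauchy integrals and polynomial operations. Hence $u$ is uniformly bounded on $\{|z|\geq2R\}$. The same argument applies to $v$.

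The rational matrices $S_\tau^{\pm1}$ are thus uniformly bounded on $\{|z|=2R\}$, and their poles have fixed positions and bounded orders. So every sequence $S_{\tau_i}$ has a subsequence converging to a regular map $\C\setminus\{z_1,\dots,z_N\}\to G^c$ which satisfies \eqref{Eq_Gauss}. At $z_j$ the limit lies in the closure of the Schubert cell of $\lambda_j$. This cell is closed because $\lambda_j$ is minuscule. Hence the limit lies in $\sW_\mu$.
\qed

\end{document}
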